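\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\TT{\mathbb T}\def\RR{\mathbb R}\def\p{\partial}\def\g{\gamma}
\def\l{\lambda}\def\ep{\epsilon}\def\Om{\Omega}\def\vt{\vartheta}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{\underline{#1}}\ }

\begin{document}
\title[Sharp illposedness of $\alpha$-patches]{The $\alpha$-SQG patch problem is illposed in $C^{k,\beta}$ and $W^{s,p}$: the full range and the sharp loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study patches of the $\alpha$-SQG equations for all $0<\alpha<1$, including the SQG case $\alpha=\frac12$. We prove that the patch problem is strongly illposed in every H\"older space $C^{k,\beta}$ with $k+\beta>1$ and in every Sobolev space $W^{s,p}$ with $s>1$ and $p\ne2$: a generic initial domain has no solution in its own class. Above an explicit threshold we determine the loss exactly. Every initial domain has a solution with $\min\{2\alpha,1\}|\frac12-\frac1p|$ fewer derivatives, and a generic one has no solution with a smaller loss.
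\end{abstract}
\maketitle

\section{Introduction}

\subsection{The $\alpha$-SQG equations}
For $0<\alpha<1$, the $\alpha$-SQG equation for a scalar $\omega$ on $\RR^2$ is
\begin{equation}\label{sqg}
\p_t\omega+v\cdot\nabla\omega=0,\qquad v=-\nabla^\perp\psi,\qquad \psi=|\cdot|^{-2\alpha}*\omega .
\end{equation}
Other normalizations of $v$ amount to rescaling time. The 2D Euler equation arises in the limit $\alpha\to0$, and $\alpha=\frac12$ is the surface quasi-geostrophic (SQG) equation.

\subsection{The $\alpha$-SQG patch problem}
A patch is a solution $\omega=\chi_{\Om_t}$, and one asks whether $\p\Om_t$ keeps its initial regularity. For the Euler equation it does in $C^{k,\beta}$, $k\geq1$, $0<\beta<1$ \cite{Ch,BC}, and in $W^{2,p}$, $1<p<\infty$, though not in $C^2$ \cite{KL0}.

For $\alpha>0$, local existence was established for smooth fronts by Rodrigo \cite{Ro}, and in $L^2$-based spaces by Gancedo \cite{Ga} and Chae--Constantin--C\'ordoba--Gancedo--Wu \cite{CCCGW}. The required regularity has since come down to $H^2$ for $\alpha<\frac12$ and $H^3$ for $\alpha>\frac12$ \cite{GP}, and to $H^{2+}$ and then $H^2$ for SQG \cite{GNP,CS}. For uniqueness see \cite{Luo,CS}. For fronts that are graphs over the line, Ai and Avadanei \cite{AA} proved wellposedness in $H^s$ for $s>\frac32+\alpha$, with the endpoint when $\alpha\neq\frac12$.

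The closest work to ours is that of Kiselev and Luo \cite{KL}. They discovered that dispersion along the boundary destroys regularity that is not measured in $L^2$. For $0<\alpha<\frac12$ they proved strong illposedness in $C^{2,\beta}$, $0\le\beta<1$, and in $W^{2,p}$, $p>\frac1{1-2\alpha}$, $p\neq2$, with a small unspecified loss.

\subsection{Motivation}
The proof in \cite{KL} needs a curvature and a Lagrangian flow on the boundary. It therefore does not reach the classical spaces $C^{1,\beta}$, small $p$, or $\alpha\ge\frac12$. Illposedness for $k>2$ is stated there as an expectation, the optimal loss is left open, and it is suggested that SQG patches might be wellposed outside the $L^2$ scale. We address the following questions.
\begin{center}
\emph{Is the patch problem wellposed for any $\alpha>0$, $s>1$ and $p\ne2$?\\ If not, how many derivatives are lost?}
\end{center}

\subsection{Main results}
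We write $B^r_p$ for the Besov space $B^r_{p,\infty}(\TT)$. For $s=k+\beta$ with $0\le\beta<1$, $W^{s,\infty}$ means $C^{k,\beta}$. Thus $B^{s+\ep}_p\subset W^{s,p}\subset B^s_p$ for all $\ep>0$, and $B^s_\infty=C^{k,\beta}$ if $0<\beta<1$. All domains are enclosed by $C^1$ Jordan curves, oriented counterclockwise.

\begin{definition}\label{def}
A family of domains $\Om_t$, $0\le t\le T$, is an \emph{$\alpha$-patch} if for every $t$ and $\varphi\in C_c^\infty(\RR^2)$
\begin{equation}\label{weak}
\int_{\Om_t}\varphi-\int_{\Om_0}\varphi=\int_0^t\int_{\Om_{t'}}v\cdot\nabla\varphi\,dx\,dt',
\end{equation}
where $v\in L^1_{\rm loc}$ is given by \eqref{sqg} with $\omega=\chi_{\Om_{t'}}$. For $r>1$, it is a \emph{$B^r_p$ patch} if the constant-speed parametrizations $\g_t:\TT\to\p\Om_t$ are bounded in $B^r_p$, have equicontinuous derivatives, and satisfy $|\g_t(x)-\g_t(y)|\ge c|x-y|$ with a fixed $c>0$.
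\end{definition}

Equicontinuity is automatic if $r>1+\frac1p$. The uniform chord-arc bound is the usual requirement \cite{Ga,CS}. It is not listed in the definition in \cite{KL}, but it is used there to construct the flow.

Near any smooth Jordan curve $\Gamma$ with outer normal $\mathbf N$, fix an area-preserving chart
\[
\Phi(x,\eta)=\Gamma(x)+y(x,\eta)\mathbf N(x),\quad (x,\eta)\in\TT\times[-2d,2d],\qquad y(x,0)=0,\quad \p_\eta y>0 .
\]
Let $\Om(h)$ be the domain enclosed by $x\mapsto\Phi(x,h(x))$. Let $X$ be the closure of $C^\infty(\TT)$ in $W^{s,p}\cap C^1$, and let $U=\{h\in X:\sup|h|<d\}$. A property holds for a \emph{generic $W^{s,p}$ domain} if, for every such chart, $\Om(h)$ has it for all $h$ in a residual subset of $U$. Such domains exist arbitrarily close to every smooth domain.

\begin{theorem}\label{thm1}
Let $0<\alpha<1$, $1\le p\le\infty$, $p\ne2$, and $s>1$. There is $r\in(1,s)$ such that a generic $W^{s,p}$ domain is not the initial datum of a $B^r_p$ patch on any interval $[0,\delta]$, $\delta>0$. In particular, the $\alpha$-patch problem is strongly illposed in $W^{s,p}$.
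\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item The theorem covers $W^{2,p}$ for all $p\neq2$, including $p=1$, and $C^{k,\beta}$ for all $k\ge1$ and $0\le\beta\le1$ with $k+\beta>1$. For $\beta=1$, take $s=k+1$.
\item SQG patches are thus no exception. Their dispersion relation is $\xi\log|\xi|$ (see \cite{HS}), whose second derivative does not vanish.
\end{enumerate}
\end{remark}

Throughout the paper we set
\[
a=2\alpha,\quad b=\min\{a,1\},\quad \sigma_\pm=b\max\{0,\pm(\tfrac12-\tfrac1p)\},\quad \sigma=\sigma_++\sigma_-=b\,|\tfrac12-\tfrac1p| .
\]

\begin{theorem}\label{thm2}
Let $0<\alpha<1$, $1\le p\le\infty$, and $s>s_0:=1+\frac1p+\alpha+\sigma_+$.
\begin{enumerate}
\item[(i)] Every domain with $B^s_p$ boundary is the initial datum of a $B^{s-\sigma}_p$ patch on some interval $[0,T]$, $T>0$.
\item[(ii)] If $p\ne2$, a generic $W^{s,p}$ domain is not the initial datum of a $B^r_p$ patch for any $r>s-\sigma$ on any interval $[0,\delta]$, $\delta>0$.
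\end{enumerate}
Part {\rm(ii)} holds in the larger range $s\ge1+bq$, where $q=\max\{1,\frac12+\frac1p\}$.
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item For $\alpha\le\frac12$ and $k+\beta>1+2\alpha$, a generic $C^{k,\beta}$ patch loses exactly $\alpha$ derivatives. For $\alpha<\frac12$ and $p>\frac1{1-\alpha}$, a generic $W^{2,p}$ patch loses exactly $\alpha|1-\frac2p|$. This determines the optimal loss in every case treated in \cite{KL}.
\item Part (i) gives solutions for data that need not be $H^2$, such as $C^{1,\beta}$ data with $\beta>2\alpha$. For $p=2$ there is no loss, and $s_0$ is the threshold found for fronts in \cite{AA}.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}
The mechanism is that of \cite{KL}, and for $\alpha<\frac12$ the number $\sigma$ is the classical $L^p$ loss of the multiplier $e^{i\xi|\xi|^{2\alpha-1}}$ \cite{Wa,Mi}. We use neither the curvature nor the flow of a rough solution. The illposedness proof has three steps.
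\begin{enumerate}
\item We show that every Lipschitz solution stays close to a smooth approximate solution with the same datum. This uses the relative energy method, as in Dafermos \cite{Da}.
\item Near an arbitrary smooth domain we build an approximate solution carrying a train of wave packets. The packets focus if $p>2$ and spread if $p<2$.
\item Baire's theorem turns the resulting norm growth into nonexistence.
\end{enumerate}
For existence we use Gancedo's constant-speed parametrization \cite{Ga}, with the tangent angle as the unknown as in \cite{HLS}. The nonlinear terms have cancellations related to those in \cite{GNP,AA}. We propagate $L^p$ norms of local $L^2$ averages, taken at each frequency over the distance that the waves travel. Norms adapted to a dispersive flow in a similar spirit appear in \cite{Sm}.

\subsection{Final remarks}
We do not treat the scale-invariant space $C^1$. For $1<s\le s_0$ we prove a loss but no matching existence result. Uniqueness is not asserted in Theorem \ref{thm2}(i), and it is not needed in any proof.

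\subsection{Plan of the paper}
Section \ref{s2} fixes notation. Section \ref{s3} reduces the problem to an equation for a graph, and Section \ref{s4} proves stability for it. The wave packets are built in Section \ref{s5}. Section \ref{s6} proves Theorems \ref{thm1} and \ref{thm2}(ii), and Section \ref{s7} proves Theorem \ref{thm2}(i).

\section{Preliminaries}\label{s2}

\subsection{Notation}
We write $\TT=\RR/2\pi\mathbb Z$, $|f|_p=|f|_{L^p(\TT)}$, $\langle f,g\rangle=\int_\TT fg$, $t_+=\max\{t,0\}$, and $\delta_zf(x)=f(x+z)-f(x)$. Integrals in $z$ are over $[-\pi,\pi]$ unless indicated. The symbol $O(\l^{-\infty})$ means $O(\l^{-n})$ for every $n$.

The Littlewood--Paley projections $\Delta_j$, $j\ge0$, localize to $2^{j-1}<|\xi|<2^{j+1}$, and $S_jf$ is the mean of $f$ plus $\sum_{l<j}\Delta_lf$. The norm of $B^r_p$ is $|f|_p+\sup_j2^{jr}|\Delta_jf|_p$. For $r>0$, composition with a smooth function maps bounded subsets of $B^r_p\cap L^\infty$ to bounded subsets.

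\subsection{Changes of parameter}
\begin{lemma}\label{repar}
Let $r>1$. Let $\xi$ range over a $C^1$-precompact family of diffeomorphisms of $\TT$ with $\xi'\ge c>0$ and $\xi'$ bounded in $B^{r-1}_p$. Let $f$ range over a bounded subset of $B^r_p\cap C^1$. Then $f\circ\xi^{-1}$ is bounded in $B^r_p$.
\end{lemma}
\begin{proof}
For large $j$, the map $\xi_j=\mathrm{id}+S_j(\xi-\mathrm{id})$ has $\xi_j'\ge c/2$. The functions $h_j=S_jf\circ\xi_j^{-1}$ are uniformly Lipschitz, so
\[
|f\circ\xi^{-1}-h_j|_p\lesssim|f-S_jf|_p+|\xi-\xi_j|_p\lesssim2^{-jr}.
\]
For an integer $m>r$, the chain rule and the Gagliardo--Nirenberg inequality give $|\p^mh_j|_p\lesssim1+|\p^mS_jf|_p+|\p^m\xi_j|_p\lesssim2^{j(m-r)}$. Adding the two bounds after applying $\Delta_j$ proves the lemma.
\end{proof}

\section{From patches to graphs}\label{s3}

Fix a chart $\Phi$. In Sections \ref{s3} and \ref{s4}, $h$ is Lipschitz with $|h|<2d$, and constants may depend on its Lipschitz norm. Define
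\[
\Psi(h)(x)=\int_{\Om(h)}|\Phi(x,h(x))-Y|^{-a}\,dY .
\]

\subsection{The graph equation}
By a \emph{solution} of
\begin{equation}\label{graph}
\p_th=\p_x\Psi(h)
\end{equation}
we mean a continuous function, uniformly Lipschitz in $x$, that satisfies the equation in the sense of distributions.

\begin{lemma}\label{tograph}
Let $\Om_t$ be a $B^r_p$ patch with $\Om_0=\Om(h_0)$, where $h_0\in C^1$ and $|h_0|<d$. Then on a short time interval $\Om_t=\Om(h(t))$, where $h$ is a solution of \eqref{graph} with $|h|\le d$ that is bounded in $B^r_p$.
\end{lemma}
\begin{proof}
Since $a<2$ and $\chi_\Om\in BV$, the stream function $\psi$ is continuous and lies in $W^{1,1}_{\rm loc}$. Stokes' theorem gives
\begin{equation}\label{stokes}
\int_\Om v\cdot\nabla\varphi=-\oint_{\p\Om}\psi\,d\varphi .
\end{equation}
The family $\g_t$ is precompact in $C^1$, and any limit as $t\to0$ is an embedding. By \eqref{weak} this limit encloses $\Om_0$. Hence for small $t$ we have $\Phi^{-1}\circ\g_t=(\xi,\eta)$ with $|\eta|\le d$ and $\xi'\ge c>0$. By Lemma \ref{repar}, $h=\eta\circ\xi^{-1}$ is bounded in $B^r_p\cap C^1$.

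Take $\varphi$ with $\varphi\circ\Phi(x,\eta)=\phi(x)$ for $|\eta|\le d$. Since $\Phi$ preserves area, \eqref{weak} and \eqref{stokes} give $\frac d{dt}\langle h,\phi\rangle=-\langle\Psi(h),\phi_x\rangle$. Weak continuity in time and the Lipschitz bound imply that $h$ is continuous.
\end{proof}

\subsection{The structure of $\Psi$}
Put
\[
k(x,\eta,z,\zeta)=|\Phi(x+z,\eta+\zeta)-\Phi(x,\eta)|^{-a},\qquad F(x,\eta,z,\zeta)=\int_0^\zeta k(x,\eta,z,\zeta')\,d\zeta'.
\]
The difference inside $k$ has length comparable to $|z|+|\zeta|$, and its $(x,\eta)$-derivatives are $O(|z|+|\zeta|)$. Thus, for $|\zeta|\lesssim|z|$,
\begin{equation}\label{kernel}
|\p_{x,\eta}^i\p_\zeta^jF|\lesssim|z|^{1-a-j}\qquad(i,j\ge0).
\end{equation}
For a constant $\eta$, let $f(x,\eta)=\Psi(\eta)(x)$. By the divergence theorem,
\[
f(x,\eta)=\frac1{2-a}\int\frac{\det(\delta_z\Phi,\p_z\delta_z\Phi)}{|\delta_z\Phi|^a}\,dz .
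\]
All $(x,\eta)$-derivatives of the integrand are $O(|z|^{1-a})$, so $f$ is smooth. Comparing $\Om(h)$ with the domain of constant height $h(x)$, we obtain
\begin{equation}\label{Psi}
\Psi(h)(x)=f(x,h(x))+\int F(x,h(x),z,\delta_zh(x))\,dz .
\end{equation}
By \eqref{kernel} we may differentiate under the integral. Hence $\Psi$ is a smooth map from Lipschitz functions to $L^\infty$, and it takes smooth functions of $(x,t)$ to smooth functions. Also $\Psi(h_n)\to\Psi(h)$ uniformly if $h_n\to h$ uniformly with bounded Lipschitz norms. With coefficients evaluated as in \eqref{Psi},
\begin{align}
D\Psi(h)u&=e_hu+\int k\,\delta_zu\,dz,\qquad e_h=f_\eta+\int F_\eta\,dz,\label{D1}\\
D^2\Psi(h)[u,u]&=f_{\eta\eta}u^2+\int\big(F_{\eta\eta}u^2+2k_\eta u\,\delta_zu+k_\zeta(\delta_zu)^2\big)\,dz.\label{D2}
\end{align}

Define $|u|_*^2=|u|_2^2+\iint|z|^{-a}|\delta_zu|^2\,dz\,dx$. By Plancherel's theorem, $|u|_*\sim|u|_2$ if $a<1$, and $|u|_*\sim|u|_{H^{(a-1)/2}}$ if $a>1$. If $a=1$, then $|u|_*^2\sim\sum\log(2+|\xi|)|\hat u(\xi)|^2$. Let $\nu=1$ if $a\ge1$, and fix any $\nu\in(a,1)$ if $a<1$.

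\begin{lemma}\label{forms}
The forms $B_h(u,w)=\langle D\Psi(h)u,w\rangle$ and $\mathcal T_h(u,u',w)=\langle D^2\Psi(h)[u,u'],w\rangle$ are symmetric in all their Lipschitz arguments. For a large constant $C$,
\[
|B_h(u,w)|\lesssim|u|_*|w|_*,\qquad C|u|_2^2-B_h(u,u)\sim|u|_*^2,\qquad|\mathcal T_h(u,u,w)|\lesssim|w|_{C^\nu}|u|_*^2 .
\]
\end{lemma}
\begin{proof}
In \eqref{D1}, $e_h$ is bounded, and $k\sim|z|^{-a}$ is symmetric in the two points $x$ and $x+z$. So
\begin{equation}\label{B}
B_h(u,w)=\int e_huw\,dx-\frac12\iint k\,\delta_zu\,\delta_zw\,dz\,dx,
\end{equation}
which proves the claims on $B_h$. Differentiating the symmetry of $B_h$ in $h$ gives that of $\mathcal T_h$. Hence $\mathcal T_h(u,u,w)$ is the derivative of $B_h(u,u)$ as $h$ moves in the direction $w$:
\[
\mathcal T_h(u,u,w)=\int\Big(f_{\eta\eta}w+\int(F_{\eta\eta}w+k_\eta\delta_zw)\,dz\Big)u^2\,dx-\frac12\iint(k_\eta w+k_\zeta\delta_zw)(\delta_zu)^2\,dz\,dx .
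\]
Now use \eqref{kernel} and $|\delta_zw|\le|z|^\nu|w|_{C^\nu}$. When $a<1$, note that $|z|^{\nu-1-a}$ is integrable.
\end{proof}

\section{Stability of rough solutions}\label{s4}

In the next estimates, only the approximate solution is required to be more than Lipschitz or $H^{3/2}$.

\begin{proposition}\label{stab}
Let $h$ be a solution of \eqref{graph}, and let $G$ be smooth, with $|h|,|G|\le d$. Put $u=h-G$ and $\rho=G_t-\p_x\Psi(G)$. The constants below depend only on the chart, $a$, $\nu$, and the Lipschitz norms of $h$ and $G$ in $x$.
\begin{enumerate}
\item[(i)] We have $\frac d{dt}|u|_2^2\lesssim(1+|G_x|_{C^\nu})|u|_*^2+|\rho|_2|u|_2$.
\item[(ii)] If $a>1$ and $h$ is bounded in $H^{3/2}$, there is a Lipschitz function $\mathcal E(t)\sim|u|_*^2$ with
\[
\mathcal E'\lesssim(1+|G_x|_{C^1}+|G_t|_{C^1})\,\mathcal E+|\rho|_*\,\mathcal E^{1/2}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
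\step{Proof of (i).}
Since $u\in L^\infty H^1$ and $u_t\in L^\infty H^{-1}$,
\[
\tfrac12\tfrac d{dt}|u|_2^2=-\langle\Psi(G+u)-\Psi(G),u_x\rangle-\langle\rho,u\rangle .
\]
We estimate the first pairing at a fixed time. By mollification we may assume that $u$ is smooth. Put $h_\tau=G+\tau u$ and $I(\tau)=B_{h_\tau}(u,u_x)$. The pairing equals $\int_0^1I\,d\tau$, and $I'=\mathcal T_{h_\tau}(u,u,u_x)$ by symmetry.

Consider \eqref{B} with $w=u$ and $h=h_\tau$. The total $x$-derivative of its integrand has integral zero, which reads
\[
2I(\tau)+\mathcal T_{h_\tau}(u,u,G_x+\tau u_x)+B^\sharp(u,u)=0 .
\]
Here $B^\sharp$ is \eqref{B} with $f,F,k$ replaced by their partial derivatives in $x$, so $|B^\sharp(u,u)|\lesssim|u|_*^2$ by \eqref{kernel}. By Lemma \ref{forms},
\[
|(\tau^2I)'|=\tau|2I+\tau I'|\lesssim\tau(1+|G_x|_{C^\nu})|u|_*^2 .
\]
Integration from $0$ gives $|I(\tau)|\lesssim(1+|G_x|_{C^\nu})|u|_*^2$, as required.

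\step{Proof of (ii).}
Let $H(h)=-\int_0^1\langle\Psi(\tau h),h\rangle\,d\tau$. The symmetry of $B$ gives $DH=-\Psi$. We first show that $H(h(t))$ is constant. By \eqref{kernel} and \eqref{Psi},
\[
|\delta_y\Psi(h)|_2\lesssim|y|+\int|z|^{-a}|\delta_z\delta_yh|_2\,dz\lesssim|y|+|\delta_yh_x|_2 .
\]
So $\Psi(h)$ is bounded in $H^{1/2}$. If $J_n$ are mollifiers in $x$, the same is true of $\Psi(J_nh)$, which therefore converges to $\Psi(h)$ weakly in $H^{1/2}$. Hence
\[
\tfrac d{dt}H(J_nh)=-\langle\Psi(J_nh),J_n\p_x\Psi(h)\rangle\to-\langle\Psi(h),\p_x\Psi(h)\rangle=0
\]
boundedly, while $H(J_nh)\to H(h)$. This proves conservation.

The relative energy is
\[
E=H(h)-H(G)+\langle\Psi(G),u\rangle=-\int_0^1(1-\tau)B_{h_\tau}(u,u)\,d\tau .
\]
By Lemma \ref{forms}, $\mathcal E=E+C|u|_2^2\sim|u|_*^2$. Using conservation and $\langle\p_x\Psi(G),\Psi(G)\rangle=0$, we find
\begin{align*}
E'&=B_G(u,G_t)-\langle\p_x\Psi(G),\Psi(h)-\Psi(G)\rangle\\
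&=-\langle\Psi(h)-\Psi(G)-D\Psi(G)u,G_t\rangle+\langle\Psi(h)-\Psi(G),\rho\rangle .
\end{align*}
Taylor's formula and Lemma \ref{forms} bound this by $C|G_t|_{C^1}|u|_*^2+C|\rho|_*|u|_*$. Adding a multiple of (i) finishes the proof.
\end{proof}

\section{Dispersive estimates near a smooth patch}\label{s5}

\subsection{The linearized operator}
Let $\bar h_0$ be smooth with $|\bar h_0|<d$. Equation \eqref{graph} recursively determines smooth Taylor coefficients at $t=0$ for a solution with this datum. By Borel's lemma there is a smooth $\bar h(x,t)$ with $\bar h(0)=\bar h_0$ such that $\bar h_t-\p_x\Psi(\bar h)$ vanishes to infinite order at $t=0$. Constants may now depend on $\bar h$.

Let $\mathcal L=\p_xD\Psi(\bar h)$. For $h=\bar h$, the kernel in \eqref{D1} is smooth for $z\ne0$. Near $z=0$ it is $|z|^{-a}$ times a smooth function, whose value at $z=0$ is $\mathsf w(x,t)=|\p_x[\Phi(x,\bar h)]|^{-a}>0$. Taking the Fourier transform in $z$, we see that $D\Psi(\bar h)$ is a pseudodifferential operator. Modulo $S^{a-2}$, its symbol for $\zeta\ge1$ is $V(x,t)+\mathsf w(x,t)m(\zeta)$, where $V$ is smooth, $V$ and $m$ are real, and
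\[
m'(\zeta)=-c_a\zeta^{a-2},\qquad c_a=2\Gamma(2-a)\sin(\pi a/2)>0 .
\]
So for every $\ep>0$, $\mathcal L$ has order at most $1+a-b+\ep$. Modulo $S^{a-b+\ep}$, its symbol is $i\mathsf p$, where
\begin{equation}\label{symbol}
\mathsf p=\zeta\,(V+\mathsf w\,m(\zeta)),\qquad \p_\zeta^2\mathsf p=-ac_a\mathsf w\,\zeta^{a-2}.
\end{equation}

\subsection{The phases}
Fix $0<\kappa<b$ and $0<\ep<b-\kappa$. For a large integer $M$, let
\[
N=\lfloor M^{\kappa/(1-\kappa)}\rfloor,\qquad\l=MN,\qquad T=N\l^{-a},\qquad\Lambda=\l^{a-b+\ep}.
\]
Then $N\sim\l^\kappa$, and both $T$ and $T\Lambda$ are bounded by a negative power of $\l$. Fix a focusing time $t_*\in\{0,T\}$.

\begin{lemma}\label{phase}
For $\xi\in[\l,2\l]$ and $t\in[0,T]$ there is a real solution $\phi(x,t,\xi)$ of $\phi_t=\mathsf p(x,t,\phi_x)$ with $\phi(x,t_*,\xi)=\xi x$ and $\phi-\xi x$ periodic in $x$. For all $i,j\ge0$,
\begin{equation}\label{phi}
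|\p_x^i(\l\p_\xi)^j\phi_t|\lesssim\l\Lambda,\qquad \p_x^i(\l\p_\xi)^j(\phi-\xi x)=o(\l),\qquad|\phi_{\xi\xi}|\sim|t-t_*|\l^{a-2}.
\end{equation}
Moreover, for integer $\xi$ we have $(\p_t-\mathcal L)e^{i\phi}=\Lambda c\,e^{i\phi}$, where $c$ and all its $x$-derivatives are bounded uniformly in $\l$, $\xi$, $t$.
\end{lemma}
\begin{proof}
In the time variable $t'=\Lambda(t-t_*)$, the function $\phi/\l$ must solve the Hamilton--Jacobi equation with Hamiltonian $\mathsf p(x,t,\l\zeta)/(\l\Lambda)$ and datum $(\xi/\l)x$. All derivatives of this Hamiltonian are uniformly bounded for $\frac12\le\zeta\le3$, and $|t'|\le T\Lambda\to0$. The method of characteristics gives $\phi$ and the first two bounds. Next,
\[
(\p_t-\mathsf p_\zeta\p_x)\phi_{\xi\xi}=\mathsf p_{\zeta\zeta}\,\phi_{x\xi}^2,\qquad\phi_{x\xi}=1+o(1),\qquad\phi_{\xi\xi}|_{t=t_*}=0 .
\]
Integration along characteristics and \eqref{symbol} give the third bound.

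Finally we use the following standard fact \cite[Chapter VIII, \S7]{Ta}. If $P$ has order $n$ and symbol $P(x,\zeta)$, then $e^{-i\phi}Pe^{i\phi}=P(x,\phi_x)+O(\l^{n-1})$ in every $C^j$, uniformly when $\phi_x/\l$ is bounded in $C^\infty$ and bounded away from zero. With $P=\mathcal L$ this gives the last claim.
\end{proof}

\subsection{The wave packets}
For an amplitude $c(x,t,\xi)$, put
\[
S[c]=\sum_{N\le n<2N}c(x,t,nM)\,e^{i\phi(x,t,nM)},\qquad D(t)=(1+\l^a|t-t_*|)^{-1/2}.
\]

\begin{lemma}\label{sums}
Suppose that $c$ and all its $x$-derivatives are uniformly bounded. Then $|\p_x^jS[c]|_2\lesssim\l^jN^{1/2}$. If the same bounds hold for $\l\p_\xi c$, then $|\p_x^jS[c]|_\infty\lesssim\l^jND(t)$. Moreover $|\re S[1]|_2^2\sim N$, and up to an error $O(\l^{-\infty})$ in every $C^j$, the spectrum of $S[1]$ lies in $[\l/2,3\l]$.
\end{lemma}
\begin{proof}
We have $\p_xS[c]=\l S[\tilde c]$, where $\tilde c$ obeys the same hypotheses as $c$. So we may take $j=0$. For $n\ne n'$, the difference of the corresponding phases has $x$-derivative $M(n-n')(1+o(1))$, and its higher derivatives are $O(M|n-n'|)$. Repeated integration by parts shows that the off-diagonal terms in $|S[c]|_2^2$ are $O(M^{-\infty})=O(\l^{-\infty})$. The same argument shows that $\int S[1]^2\,dx=O(\l^{-\infty})$, and it gives the spectral localization.

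For the $L^\infty$ bound we use van der Corput's test \cite[Theorem 5.9]{Ti}. If $f$ is real and $|f''|\sim\delta$ on an interval $J$ of length at most $N$, then $|\sum_{n\in J}e^{if(n)}|\lesssim N\delta^{1/2}+\delta^{-1/2}$. Take $f(n)=\phi(x,t,nM)$ and put $\tau=\l^a|t-t_*|\le N$. By \eqref{phi} we have $\delta=\tau/N^2$, so the bound is $O(N\tau^{-1/2})$. Combine this with the trivial bound $N$, and sum by parts to insert $c$.
\end{proof}

For $0<A\le(\l N)^{-1}$, define
\begin{equation}\label{packet}
g=A\re S[1],\qquad G=\bar h+g,\qquad Z(t)=\l^{1+a+\ep}AND(t).
\end{equation}
For large $\l$ we have $|G|\le d$, and $G$ is uniformly Lipschitz in $x$. The function $g(t_*)$ is $A$ times the real part of a modulated Dirichlet kernel in the variable $Mx$. At the other endpoint, $D\sim N^{-1/2}$. Hence, for $1\le p\le\infty$,
\begin{equation}\label{ends}
|g(t_*)|_p\lesssim AN^{1-1/p}\log\l,\qquad|g(T-t_*)|_p\lesssim AN^{1/2}.
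\end{equation}

\begin{lemma}\label{resid}
On $[0,T]$, the residual $\rho=G_t-\p_x\Psi(G)$ satisfies
\[
|\p_x^j\rho|_2\lesssim\l^j(\Lambda+Z(t))AN^{1/2}+O(\l^{-\infty}),\qquad j=0,1 .
\]
\end{lemma}
\begin{proof}
Write
\[
\rho=(\bar h_t-\p_x\Psi(\bar h))+(\p_t-\mathcal L)g-\p_xQ,\qquad Q=\int_0^1(1-\tau)D^2\Psi(\bar h+\tau g)[g,g]\,d\tau .
\]
The first term is $O(\l^{-\infty})$. The second equals $\Lambda A\re S[c]$ by Lemma \ref{phase}, and Lemma \ref{sums} applies to it.

For $Q$ we use \eqref{D2}. Since $|\p_x^i(\bar h+\tau g)|\lesssim\l^{i-1}$ for $i\ge1$, each total $x$-derivative of a coefficient there costs at most a factor $\l$ in \eqref{kernel}. Each derivative of $g$ also costs $\l$ in the bounds of Lemma \ref{sums}, and a difference $\delta_z$ gains a factor $\mu_z=\min\{1,\l|z|\}$. Estimating one copy of $g$ in $L^\infty$ and the other in $L^2$, we get
\[
|\p_x^jQ|_2\lesssim\l^j\cdot AND\cdot AN^{1/2}\Big(1+\int\big(|z|^{-a}\mu_z+|z|^{-1-a}\mu_z^2\big)\,dz\Big).
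\]
The last factor is $O(\l^a)$. The cases $j=1,2$ finish the proof.
\end{proof}

\section{Proof of illposedness}\label{s6}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}(ii)]
We work with parameters $\kappa$ and $r>1$ such that
\begin{equation}\label{param}
0<\kappa<b,\qquad\kappa q\le s-1,\qquad r>s-\kappa|\tfrac12-\tfrac1p| .
\end{equation}
For Theorem \ref{thm2}(ii), we assume $s\ge1+bq$, which follows from $s>s_0$. It suffices to treat each member of a sequence $r\downarrow s-\sigma$, and we take $\kappa$ close to $b$. For Theorem \ref{thm1} with $a\le1$, any choice in \eqref{param} with $r<s$ will do. For Theorem \ref{thm1} with $a>1$, the choice is made in Step 3. In all cases $\ep>0$ is chosen last and small, and $\nu=a+\ep$ if $a<1$.

\step{Step 1: Reduction by Baire's theorem.}
For $K\in\mathbb N$, let $\mathcal F_K$ be the set of $h_0\in U$ for which \eqref{graph} has a solution on $[0,1/K]$ with
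\[
h(0)=h_0,\qquad|h|\le d,\qquad|h_x(t)|_\infty+|h(t)|_{B^r_p}\le K .
\]
By Lemma \ref{tograph}, $\bigcup_K\mathcal F_K$ contains every $h_0\in U$ for which $\Om(h_0)$ is the datum of a $B^r_p$ patch. Solutions with these bounds have $h_t$ bounded in $W^{-1,\infty}$, so they are precompact in the uniform norm. The continuity of $\Psi$ then shows that $\mathcal F_K$ is closed in $U$. It remains to show that it has empty interior.

Suppose not. Then $\mathcal F_K$ contains a neighborhood of a smooth function $\bar h_0$.

\step{Step 2: The perturbation.}
Apply Section \ref{s5} to $\bar h_0$, with
\[
t_*=\begin{cases}T,&p>2,\\0,&p<2,\end{cases}\qquad A=\l^{-s-2\ep}N^{q-3/2}.
\]
By \eqref{param}, $\l AN\to0$. By \eqref{ends}, $|g(0)|_p\lesssim\l^{-s-2\ep}\log\l$. Together with Lemma \ref{sums}, these facts show that $g(0)\to0$ in $B^{s+\ep}_p\cap C^1$, and hence in $X$. So for large $\l$ we have $G(0)\in\mathcal F_K$ and $T\le1/K$.

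Let $h$ be a corresponding solution and put $u=h-G$, so that $u(0)=0$. Since $\int_0^TD\,dt\lesssim\l^{-a}N^{1/2}$,
\begin{equation}\label{intZ}
\int_0^TZ\,dt\lesssim\l^{1-s+\kappa q-\ep}\le\l^{-\ep}.
\end{equation}
Note that $AN^{1/2}\ge\l^{-s-2\ep}$. Lemma \ref{resid} and $T\Lambda\to0$ therefore give
\begin{equation}\label{intrho}
\int_0^T|\p_x^j\rho|_2\,dt=o(\l^jAN^{1/2}),\qquad j=0,1 .
\end{equation}

\step{Step 3: The solution follows the packets.}
We claim that
\begin{equation}\label{claim}
\langle u(T),g(T)\rangle=o(A^2N).
\end{equation}
As $|g|_2\sim AN^{1/2}$, it is enough to have $|u(T)|_2=o(AN^{1/2})$.

\emph{Case $a<1$.} Here $|u|_*\sim|u|_2$, and $|G_x|_{C^\nu}\lesssim1+Z$ by Lemma \ref{sums}. The required bound follows from Proposition \ref{stab}(i), \eqref{intZ}, \eqref{intrho}, and Gronwall's inequality.

\emph{Case $a=1$, and case $a>1$ of Theorem \ref{thm1}.} Since
\[
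|\Delta_jh|_2^2\le|\Delta_jh|_1|\Delta_jh|_\infty\lesssim2^{-j(r+1)},
\]
$h$ is bounded in $H^{r'}$ for any fixed $1\le r'<\frac{r+1}2$. Let $\mu\ge4\l$. The part of $u$ with frequencies above $\mu$ is then also bounded in $H^{r'}$. Splitting at that frequency,
\[
|u|_*^2\lesssim\mu^{a-1}\log\mu\,\big(|u|_2^2+\mu^{-2r'}\big).
\]
Also $|G_x|_{C^1}\lesssim1+\l^{1-a}Z$. Apply Gronwall's inequality to $(|u|_2^2+\mu^{-2r'})^{1/2}$, using Proposition \ref{stab}(i). We obtain $|u(T)|_2=o(AN^{1/2})$, provided that
\begin{equation}\label{mu}
\mu^{a-1}\log\mu\,\Big(T+\l^{1-a}\int_0^TZ\,dt\Big)\lesssim1,\qquad\mu^{-r'}=o(\l^{-s-2\ep}).
\end{equation}
If $a=1$, this holds with $r'=1$ and $\mu=\l^{s+1}$. If $a>1$, take $\mu=\l^{1+\kappa_1}$, choosing first $\kappa_1$ and then $\kappa>0$ so that
\[
\frac{s-1}{s+1}<\kappa_1<\kappa_1+\kappa q<\min\{1,s-1\}.
\]
The first expression in \eqref{mu} is at most $C(\l^{\kappa_1+\kappa-1}+\l^{\kappa_1+\kappa q+1-s})\log\l$, which tends to zero. Since $(1+\kappa_1)\frac{s+1}2>s$, we can choose $r<s$ satisfying \eqref{param}, and then $r'$ and $\ep$, so that $(1+\kappa_1)r'>s+2\ep$. Thus \eqref{mu} holds.

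\emph{Case $a>1$ of Theorem \ref{thm2}(ii).} Now $s\ge1+q$ and $r>s-\sigma$. If $p>2$, this gives $r>\frac32$. If $p<2$, it gives $\frac{r+1}2>\frac32$. In both cases $h$ is bounded in $H^{3/2}$, and Proposition \ref{stab}(ii) applies.

We have $g_t=A\re S[i\phi_t]$, so \eqref{phi} and Lemma \ref{sums} give $|G_x|_{C^1}+|G_t|_{C^1}\lesssim1+Z$. Interpolation in \eqref{intrho} and Gronwall's inequality yield
\[
|u(T)|_{H^{(a-1)/2}}=o(\l^{(a-1)/2}AN^{1/2}).
\]
Since $|g|_{H^{(1-a)/2}}\lesssim\l^{(1-a)/2}AN^{1/2}$, the claim \eqref{claim} follows.

\step{Step 4: The contradiction.}
By Lemma \ref{sums}, $\langle\bar h,g\rangle=O(\l^{-\infty})$. Then \eqref{claim} gives $\langle h(T),g(T)\rangle\gtrsim A^2N$. On the other hand, let $p'$ be the exponent dual to $p$. Spectral localization and \eqref{ends} give
\[
|\langle h(T),g(T)\rangle|\lesssim K\l^{-r}|g(T)|_{p'}+O(\l^{-\infty})\lesssim K\l^{-r}AN^{\min\{1/2,1/p\}}\log\l .
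\]
Inserting the value of $A$, we conclude that
\[
K\gtrsim\l^{r-s-2\ep}N^{|1/2-1/p|}/\log\l .
\]
The implicit constant is independent of $\l$. By \eqref{param}, the right side is unbounded if $\ep$ is small. This is a contradiction.
\end{proof}

\section{Proof of existence with the sharp loss}\label{s7}

We use the following local existence theorem, due to \cite{Ga} for $a\le1$ and to \cite{CCCGW} for $a>1$. For an integer $n\ge4$, every $H^n$ curve satisfying the chord-arc condition is the datum of a patch with $H^n$ boundary. Its lifespan is bounded below in terms of the $H^n$ norm and the chord-arc constant. We fix $n\ge s+6$ and derive a priori estimates for these solutions.

\subsection{The equation for the tangent angle}
Identify $\RR^2$ with $\mathbb C$ and use a constant-speed parametrization. Thus $\g_x=L(t)e^{i\theta}$ and $\theta=x+\vt$, with $\vt$ periodic. The contour equation is
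\[
\g_t=\tilde v+\mu\g_x,\qquad\tilde v=\int\Big(\frac{\g_x(x+z)}{|\delta_z\g|^a}-\frac{\g_x(x)}{L^a|z|^a}\Big)dz ,
\]
where $\mu(x,t)$ is real. By a time-dependent shift of $x$, we arrange that $\mu$ has mean zero. Put
\[
\mathsf m=\frac{\delta_z\g}{z\g_x}=\int_0^1e^{i\delta_{\tau z}\theta}\,d\tau,\qquad\mathsf n(\mathsf m)=\frac{\re\mathsf m}{|\mathsf m|^{2+a}},\qquad c=aL^{-a}.
\]
To differentiate $\tilde v$, restrict the integral to $|z|>\delta$ and use $y=x+z$ as the variable in its first term. The boundary terms equal $-2L^{-a}\delta^{1-a}\g_{xx}+O(\delta^{2-a})$. Since $\g_{xx}=i\theta_x\g_x$, we get
\[
\frac{\tilde v_x}{\g_x}=\lim_{\delta\to0}\Big(c\int_{|z|>\delta}\mathsf n(\mathsf m)\,e^{i\delta_z\theta}\,\frac{\sgn z}{|z|^{1+a}}\,dz-ic_\delta(t)\,\theta_x\Big)
\]
with real $c_\delta(t)$. We insert this in $L'/L+i\theta_t=\tilde v_x/\g_x+\mu_x+i\mu\theta_x$, and define
\[
P=\int(\mathsf n\cos\delta_z\theta-1)\frac{\sgn z}{|z|^{1+a}}\,dz,\qquad R=\int(\mathsf n\sin\delta_z\theta-\delta_z\theta)\frac{\sgn z}{|z|^{1+a}}\,dz .
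\]
The real part gives $\mu_x=L'/L-cP$. In the imaginary part, the term linear in $\theta$ is
\[
c\int(\delta_z\vt-z\vt_x)\frac{\sgn z}{|z|^{1+a}}\,dz
\]
plus an $x$-independent multiple of $\theta_x$. Consequently, modulo a function of $t$ alone,
\begin{equation}\label{angle}
\vt_t+W\vt_x=c\,(\mathcal A\vt+\mathcal A'\vt+R)-W,\qquad W_x=cP-L'/L ,
\end{equation}
where $W+\mu$ depends only on $t$. For $a\ge1$, $\mathcal A$ is the skew-adjoint Fourier multiplier given by the preceding integral, and $\mathcal A'=0$. For $a<1$, we absorb the term $z\vt_x$ in $W$ and extend the integral to $\RR$. Then $\mathcal A$ has symbol a real multiple of $i\xi|\xi|^{a-1}$, and $\mathcal A'$ is convolution with an integrable kernel.

\subsection{The nonlinear terms}
Fix $\alpha<\beta<\min\{1,\,s-1-\frac1p-\sigma_+\}$, which is possible because $s>s_0$. We assume for now that
\begin{equation}\label{boot}
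|\g|_{C^{1,\beta}}\le K,\qquad|\delta_z\g|\ge|z|/K\quad(|z|\le\pi),
\end{equation}
and we allow constants to depend on $K$. Write $\vt_j=\Delta_j\vt$.

\begin{lemma}\label{nonlin}
We have $|W_x|_\infty+|\g_t|_\infty\lesssim1$, and
\[
\p_t\vt_j+W\p_x\vt_j=c\mathcal A\vt_j+F_j,\qquad\|F_j\|\le C_m\sum_{k\ge0}2^{\alpha(k-j)_+-m(j-k)_+}\|\vt_k\|
\]
for every $m$. Here $\|\cdot\|$ is any translation-invariant Banach function norm on $\TT$ that is monotone in $|f|$, and $C_m$ does not depend on that norm.
\end{lemma}
\begin{proof}
Minkowski's and Bernstein's inequalities hold in such a norm with universal constants. By \eqref{boot}, $|\mathsf m|\ge K^{-2}$. We modify $\mathsf n$ near $0$ to make it smooth, so that $P$ and $R$ are defined for every $\vt\in C^\beta$.

Apart from the kernel, their integrands are smooth functionals $\mathcal P(\Theta)$ and $\mathcal R(\Theta)$ of the function $\Theta(\tau)=\delta_{\tau z}\theta(x)$ on $[0,1]$. Since $\mathsf n=1+O(|\Theta|_\infty^2)$, these functionals vanish at $\Theta=0$ to second and third order, respectively. They depend on $\Theta$ only through $\Theta(1)$ and $\int_0^1e^{i\Theta}$. Hence, for bounded $\Theta$ and $l\ge1$,
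\begin{equation}\label{multi}
|D^l\mathcal R(\Theta)[\Theta_1,\dots,\Theta_l]|\lesssim|\Theta|_\infty^{(3-l)_+}\prod_{i<l}|\Theta_i|_\infty\cdot\Big(|\Theta_l(1)|+\int_0^1|\Theta_l|\Big).
\end{equation}
The same holds for $\mathcal P$ with $2-l$ in place of $3-l$.

As $|\Theta|_\infty\lesssim|z|^\beta$ and $2\beta>a$, the function $P$ is bounded. So are $L'/L$, which is the mean of $cP$, and $W_x$ and $\mu$. The integrand of $\tilde v$ is $O(|z|^{\beta-a})$, and $\beta-a>-1$. This proves the first assertion.

\step{Estimate of $R$ and $P$.}
Following Meyer's telescoping argument \cite{Me}, write
\[
R=\mathrm{const}+\sum_{k\ge0}R_k,\qquad R_k=\int_0^1DR(S_k\vt+\tau\vt_k)\,\vt_k\,d\tau ,
\]
and likewise for $P$. The function $\Theta$ built from $S_k\vt+\tau\vt_k$ satisfies $|\p_x^i\Theta|\lesssim2^{ki}|z|^\beta$ for all $i\ge0$. Also
\[
\|\p_x^i\delta_y\vt_k\|\lesssim2^{ki}\min\{1,2^k|z|\}\|\vt_k\|\qquad\text{for }|y|\le|z| .
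\]
We apply the chain rule and \eqref{multi}, with the factor coming from $\vt_k$ in the last slot. This gives
\begin{align*}
\|\p_x^mR_k\|&\lesssim2^{km}\|\vt_k\|\int|z|^{2\beta-1-a}\,dz\lesssim2^{km}\|\vt_k\|,\\
\|\p_x^mP_k\|&\lesssim2^{km}\|\vt_k\|\int|z|^{\beta-1-a}\min\{1,2^k|z|\}\,dz\lesssim2^{k(m+\alpha)}\|\vt_k\| .
\end{align*}
Therefore $\|\Delta_jR\|$ and $2^{-j\alpha}\|\Delta_jP\|$ satisfy the bound claimed for $\|F_j\|$. By \eqref{angle}, so does $2^{j(1-\alpha)}\|\Delta_jW\|$. The term $\mathcal A'\vt_j$ is $O(\|\vt_j\|)$.

\step{Estimate of the commutator.}
It remains to bound $\sum_k[\Delta_j,W]\p_x\vt_k$. For $|k-j|\le3$, the kernel representation of the commutator gives the bound $C|W_x|_\infty\|\vt_k\|$. For $k>j+3$, the term equals $\Delta_j((W-S_{k-2}W)\p_x\vt_k)$ and has the same bound. The terms with $k<j-3$ sum to
\[
\Delta_j\sum_{|l-j|\le2}\Delta_lW\,\p_xS_{j-3}\vt .
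\]
Its norm is at most $C2^{j(1-\beta)}\sum_{|l-j|\le2}\|\Delta_lW\|$, which is acceptable because $\beta>\alpha$.
\end{proof}

\subsection{Local $L^2$ norms}
Let $\ell_j=2^{-j(1-b)}$. If $a<1$, regard $f$ as a periodic function on $\RR$ and set
\[
w_j(y)=\ell_j^{-1}(1+y^2/\ell_j^2)^{-5},\qquad(M_jf(x))^2=\int_\RR w_j(y-x)f(y)^2\,dy .
\]
If $a\ge1$, set $M_jf=|f|_2$. In both cases, $\|f\|_{(j)}=|M_jf|_p$ is a norm of the kind allowed in Lemma \ref{nonlin}.

If we tile $\TT$ by intervals $I$ of length $\sim\ell_j$, then
\[
\|f\|_{(j)}\sim\ell_j^{1/p-1/2}\Big(\sum_I|f|_{L^2(I)}^p\Big)^{1/p},
\]
with the usual change for $p=\infty$. H\"older's inequality for sums gives
\begin{equation}\label{windows}
\|f\|_{(j)}\lesssim2^{(j-k)_++(1-b)(\frac1p-\frac12)_+(k-j)_+}\|f\|_{(k)} .
\end{equation}
Suppose that $f$ has spectrum in $|\xi|\le2^{j+1}$. By the local Bernstein inequality, the analogous norm with intervals of length $2^{-j}$ is comparable to $|f|_p$, and $|f|_\infty\lesssim2^{j/2}\sup_I|f|_{L^2(I)}$. Each $I$ contains $\sim2^{jb}$ of the shorter intervals. Hence
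\begin{equation}\label{compare}
2^{-j\sigma_+}|f|_p\lesssim\|f\|_{(j)}\lesssim2^{j\sigma_-}|f|_p,\qquad|f|_\infty\lesssim2^{j(\frac1p+\sigma_+-\sigma_-)}\|f\|_{(j)} .
\end{equation}

\begin{lemma}\label{apriori}
Let $\varrho>\alpha+(1-b)(\frac1p-\frac12)_+$ and $y_j(t)=2^{j\varrho}\|\vt_j(t)\|_{(j)}$. As long as \eqref{boot} holds and $t\le1$, we have $|y(t)|\le e^{Ct}|y(0)|$, where $|\cdot|$ is the $\ell^2$ or the $\ell^\infty$ norm and is assumed to be locally bounded in time.
\end{lemma}
\begin{proof}
Let $f=\vt_j$ and let $X(x,t)$ be the flow of $W$. Suppose first that $a<1$. Write $w=w_j(\cdot-X)$ and $E=(M_jf(X))^2$. Then
\[
E'=\int_\RR\big((W-W(X))w'+W_xw\big)f^2+2c\int_\RR wf\mathcal Af+2\int_\RR wfF_j .
\]
The first integral is $O(E)$, because $|yw_j'(y)|\lesssim w_j(y)$.

On the spectrum of $f$, $\mathcal A$ is convolution with $A_j(y)=2^{j(1+a)}A_0(2^jy)$, for a fixed odd Schwartz function $A_0$. Therefore
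\[
2\int_\RR wf\mathcal Af=\iint(w(y)-w(y'))\,A_j(y-y')f(y)f(y')\,dy\,dy' .
\]
With $\omega=|y-y'|/\ell_j$, we have $|w(y)-w(y')|\lesssim\omega(1+\omega)^{15}\sqrt{w(y)w(y')}$. Since $2^j\ell_j\ge1$, Young's inequality bounds the double integral by $C2^{j(a-1)}\ell_j^{-1}E=CE$. Thus
\[
E'\le CE+2E^{1/2}M_jF_j(X).
\]
For $a\ge1$, the same inequality is the ordinary $L^2$ estimate.

We integrate in time and take the $L^p$ norm in $x$. The Jacobian of $X$ lies between $e^{-Ct}$ and $e^{Ct}$. Using Lemma \ref{nonlin} with $m>\varrho+1$, and then \eqref{windows}, we obtain for some $\delta>0$
\[
y_j(t)\le e^{Ct}\Big(y_j(0)+C\int_0^t\sum_k2^{-\delta|j-k|}y_k(t')\,dt'\Big).
\]
Young's and Gronwall's inequalities finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}(i)}
Mollify the initial curve and reparametrize it with constant speed. By Lemma \ref{repar}, this gives smooth curves that converge to it in $C^1$, are bounded in $B^s_p$, and have a uniform chord-arc constant. Locally, $\theta$ and $\g_x/L$ are smooth functions of one another. So the initial angles $\vt(0)$ are bounded in $B^{s-1}_p$.

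Take $\varrho=s-1-\sigma_-$. This is allowed in Lemma \ref{apriori}, since
\[
\varrho-(1-b)(\tfrac1p-\tfrac12)_+=s-1-(\tfrac1p-\tfrac12)_+>\alpha .
\]
By \eqref{compare}, $\sup_jy_j(0)\le Y$ with $Y$ independent of the approximation. The same inequalities give
\begin{equation}\label{final}
|\vt_j|_p\lesssim2^{-j(s-1-\sigma)}y_j,\qquad|\vt_j|_\infty\lesssim2^{-j(s-1-\frac1p-\sigma_+)}y_j ,
\end{equation}
with constants independent of $K$.

Choose $K$ large in terms of $Y$ and the initial curve. While \eqref{boot} holds, we have $\sup_jy_j(t)\le e^{Ct}Y$. Interpolating the bound $|\g_t|_\infty\lesssim1$ with \eqref{boot}, we also have $|\g(t)-\g(0)|_{C^1}\lesssim t^{\beta/(1+\beta)}$. For $t\le T=T(K)$, these estimates and \eqref{final} improve \eqref{boot} by a factor of two. By continuity, \eqref{boot} holds on $[0,T]$ for as long as the solution exists.

Now apply Lemma \ref{apriori} with $p=2$, $\varrho=n-1$, and the $\ell^2$ norm. It shows that the $H^n$ norm of each approximation stays bounded. Hence each of them extends to all of $[0,T]$.

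By \eqref{final}, the approximations are uniformly bounded in $B^{s-\sigma}_p\cap C^{1,\beta}$. They are also uniformly Lipschitz in time, so a subsequence converges in $C([0,T];C^1)$. The limit has constant speed and inherits these bounds and the chord-arc bound. The stream functions converge uniformly, so \eqref{stokes} allows us to pass to the limit in \eqref{weak}. The limit is the required $B^{s-\sigma}_p$ patch.\qed

\end{document}
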